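\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathtools,hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\G}{\Gamma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\uTR}{\underline{\mathrm{TR}}}
\newcommand{\Rb}{\overline{R}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tot}{Tot}
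\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A Continuum of Smashing Localizations in Stable Homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are exactly $2^{\aleph_0}$ smashing localizations of $p$-local spectra. For every prime $p$ and every height $h\ge3$, we embed the lattice of closed subsets of a Cantor set into the lattice of smashing localizations between $L_h$ and $L_h^f$. We deduce that, for a finite group $G$, any thick tensor ideal of finite $G$-spectra whose largest height is finite and at least $3$ is the class of finite acyclics of a continuum of smashing Bousfield classes. The proof is equivariant. Using norms for the cyclic $p$-groups, we turn elements of the Morava stabilizer group of height $h-1$ into profinite quasi-Galois extensions at height $h$, and we obtain idempotents as their fixed points.
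\end{abstract}

\maketitle

\section{Introduction}
A Bousfield localization $L$ of $p$-local spectra is smashing if $LX\simeq L\Sph\otimes X$ for all $X$. Such localizations behave like restriction to an open subscheme, and chromatic homotopy theory supplies two of them for each open substack $\mc M_{FG}^{\le h}$ of the moduli stack of formal groups. One is $L_h=L_{E(h)}$, which is smashing by a theorem of Hopkins and Ravenel \cite{Rav92}. The other is the finite localization $L_h^f$ away from the finite spectra of type $h+1$. Write $L\le L'$ if every $L$-local spectrum is $L'$-local. Any smashing localization other than zero and the identity satisfies
\[L_h\le L\le L_h^f\]
for some $h$ (\cite{Lurie}, Lecture 29). Ravenel's telescope conjecture \cite{Rav84}, that $L_h=L_h^f$, was therefore a proposed classification, with one smashing localization at each height.

Burklund, Hahn, Levy, and Schlank \cite{BHLS} showed that $L_h\ne L_h^f$ for $h\ge2$. Their proof passes through an intermediate smashing localization, the cyclotomic completion of Barthel, Carmeli, Schlank, and Yanovski \cite{BCSY}. To our knowledge, all examples in the literature come from these three families by finite meets and joins, and this gives finitely many at each height. One might hope that Ravenel's classification needs only a finite correction of this kind. We show that this is not the case.

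\begin{theorem}\label{1.1}
For every prime $p$ and every $h\ge3$, there are $2^{\aleph_0}$ smashing localizations $L$ with $L_h\le L\le L_h^f$. The set of all smashing localizations of $p$-local spectra has cardinality exactly $2^{\aleph_0}$.
\end{theorem}

The new localizations vary in $p$-adic families.

\begin{theorem}\label{1.2}
Let $h\ge3$. To each closed subset $C\subset\Z_p^{h-2}$ one may attach a smashing localization $L_C$ with $L_h\le L_C\le L_h^f$, in such a way that
\begin{itemize}
\item $L_C\le L_{C'}$ if and only if $C\subset C'$, and
\item $C\mapsto L_C$ takes binary unions to joins, and intersections of nonempty families to meets.
\end{itemize}
\end{theorem}

In particular, the interval $[L_h,L_h^f]$ contains an antichain of size $2^{\aleph_0}$ and a chain ordered like the real line.

Our starting point is the work of Carrick \cite{Carrick} on smashing localizations of genuine $G$-spectra. For $G=C_{p^n}$, he constructed smashing analogs $E(\mc J)$ of the Johnson-Wilson theories whose finite acyclics form a prescribed thick tensor ideal $\mc J$. Behrens and Carlisle \cite{BC} extended this to abelian groups. The thick tensor ideals themselves are now known for all finite groups \cite{BS}\cite{BHNNNS}\cite{OAI}\cite{BHLM}, and it is natural to ask how close they come to determining the smashing localizations. For a thick tensor ideal $\mc J$ of finite $p$-local $G$-spectra and a subgroup $H$, let $m_{\mc J}(H)+1$ be the least type of $\Phi^HX$ for $X\in\mc J$.

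\begin{theorem}\label{1.3}
Let $G$ be a finite group, and suppose $3\le\max_Hm_{\mc J}(H)<\infty$. Then exactly $2^{\aleph_0}$ smashing Bousfield classes of $p$-local $G$-spectra have $\mc J$ as their class of finite acyclics.
\end{theorem}

Although Theorems \ref{1.1} and \ref{1.2} are nonequivariant, we prove them using genuine $\Z_p$-spectra. Put $n=h-1$. The Euler classes of the characters of $\Z_p$ define a left idempotent in $T(h)$-local Borel $\Z_p$-spectra, which cuts out a symmetric monoidal category $\mc A$. From the norms $N_e^{C_{p^m}}$ we build a functor that takes a connective $E_\infty$-ring $A$ with an automorphism $g$ to a commutative algebra $\mc N(A,g)$ in $\mc A$. This functor is symmetric monoidal, and on $T(h)$-acyclic rings it depends only on the $T(n)$-localization. It therefore transports the Galois theory of the $K(n)$-local sphere up one height.

\begin{theorem}\label{1.4}
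Let $R$ be the connective cover of Lubin-Tate theory of height $n$, and let $g,g'$ be generic elements of the Morava stabilizer group in the sense of \ref{generic}.
\begin{itemize}
\item $\mc N(R,g)\ne0$.
\item $\mc N(R,g)\otimes\mc N(R,g)\simeq\Sph^Z\otimes\mc N(R,g)$, where $Z$ is the centralizer of $g$.
\item $\mc N(R,g)\otimes\mc N(R,g')=0$ unless $g^{p^m}$ and $g'^{p^m}$ are conjugate for some $m$.
\end{itemize}
\end{theorem}

The second item says that $\mc N(R,g)$ is a profinite version of a quasi-Galois extension (\cite{Carrick}, Definition 6.4). Its fixed points form an idempotent algebra, and we pull this back to $T(h)$-local spectra along the cyclotomic tower. The pullback is nonzero when the determinant of $g$ takes one prescribed value. The space $\Z_p^{h-2}$ in \ref{1.2} is a ball of conjugacy classes with that determinant.

We do not use the main theorem of \cite{BHLS}, but we take two ideas from that paper: cyclotomic redshift \cite{BMCSY} identifies the relevant Galois tower, and a Lichtenbaum-Quillen property makes telescopic homotopy visible in a finite range. Twisted THH also appears there and in \cite{LL}. The deduction of a Lichtenbaum-Quillen property from the Segal conjecture and the vanishing of the canonical map follows Hahn and Wilson \cite{HW}. The category $\mc A$ is analogous to the category of almost modules in Keller's counterexample to the generalized smashing conjecture \cite{Keller}.

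\subsection*{Summary}
In Section \ref{sec2}, we define $\mc A$ and prove that TR satisfies a K\"unneth formula there. In Section \ref{sec3}, we construct $\mc N$ and show that it inverts $T(n)$-equivalences. In Section \ref{sec4}, we prove that $\mc N(R,g)\ne0$. In Section \ref{sec5}, we construct the idempotents and prove the main theorems.

\subsection*{Notation and Conventions}
We work with $\infty$-categories, and all spectra are $p$-local. We fix $n\ge1$ and set $h=n+1$. A commutative ring is an $E_\infty$-ring. We write $\G=\Z_p$, with generator $\gamma$, and we set $\G_m=p^m\G$ and $C_{p^m}=\G/\G_m$. The character $\lambda_m$ of $\G$ sends $\gamma$ to $e^{2\pi i/p^m}$, and $a_m:S^0\to S^{\lambda_m}$ is its Euler class. For a profinite set $\Omega=\lim\Omega_i$, we put $\Sph^\Omega=\colim\Sph^{\Omega_i}$. A spectrum is $c$-truncated if its homotopy groups vanish above degree $c$. Cyclotomic spectra are $p$-typical, and $\TC$ is $p$-completed.

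\section{Idempotents in $\Z_p$-Spectra}\label{sec2}
In this section, we set up the category in which our idempotents will first be constructed.

\subsection{Left and right idempotents}
Let $\mc C$ be a presentably symmetric monoidal stable $\infty$-category. Following \cite{BF}, a map $e\to\one$ is a left idempotent if $e\otimes e\to e$ is an equivalence, and its cofiber $\one\to f$ is then a right idempotent. Right idempotents are the same as commutative algebras whose multiplication is an equivalence, and they correspond to the smashing localizations $f\otimes-$. Ordered by inclusion of local objects, they form a complete lattice. Meets are tensor products, and the join of $f$ and $f'$ is $f\times_{f\otimes f'}f'$. Both are preserved by colimit-preserving symmetric monoidal functors.

For a left idempotent $e$, let $e\mc C$ be the full subcategory of those $X$ with $e\otimes X\simeq X$. It is presentably symmetric monoidal with unit $e$, and $e\otimes-:\mc C\to e\mc C$ is symmetric monoidal. The inclusion $e\mc C\subset\mc C$ preserves colimits and binary tensor products.

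\begin{lemma}\label{interval}
The poset of right idempotents of $e\mc C$ is isomorphic to the poset of right idempotents $f$ of $\mc C$ with $f\ge\cofib(e\to\one)$.
\end{lemma}
\begin{proof}
A map $c\to\one$ with $c\in e\mc C$ lifts uniquely to $e$, and it is a left idempotent in $\mc C$ if and only if the lift is one in $e\mc C$. Both posets are identified with the set of such $c$ by passing to fibers.
\end{proof}

\begin{example}\label{mono}
The fiber of $L_h^f\Sph\to L_{h-1}^f\Sph$ is a left idempotent in $L_h^f$-local spectra, and $T(h)$-localization identifies the category it cuts out with $Sp_{T(h)}$ \cite{Bousfield}. Thus right idempotents in $Sp_{T(h)}$ are the same as smashing localizations of spectra with $L_{h-1}^f\le L\le L_h^f$. We have $L_h\le L$ if and only if the corresponding left idempotent in $Sp_{T(h)}$ is $K(h)$-acyclic.
\end{example}

\subsection{Genuine $\Z_p$-spectra and TR}
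Let $Sp^\G$ be the colimit of the categories $Sp^{C_{p^m}}$ along inflation, formed in presentably symmetric monoidal $\infty$-categories (see \cite{BBB}). It is compactly generated by the orbits $\G/\G_j$. An object $Y$ has fixed points $Y^{\G_j}\in Sp^{C_{p^j}}$, and it is the colimit of their inflations. The geometric $\G_j$-fixed points $\Phi_j:Sp^\G\to Sp^{C_{p^j}}$ are symmetric monoidal and preserve colimits. Isotropy separation gives cofiber sequences of spectra
\begin{equation}\label{isotropy}
(Y^{\G_{j+1}})_{hC_p}\to Y^{\G_j}\to\Phi_jY.
\end{equation}
It follows that, for $i\le j$, the cofiber of the transfer
\begin{equation}\label{transfer}
(Y^{\G_j})_{h(\G_i/\G_j)}\to Y^{\G_i}
\end{equation}
is a finite extension of homotopy orbit spectra of the $\Phi_mY$. We say $Y$ is bounded below if the $Y^{\G_j}$ are uniformly bounded below. Such objects are closed under tensor products.

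\begin{definition}
Let $\mc P$ be the limit of the categories $Sp^{C_{p^m}}$ along the functors $\Phi^{C_p}$. We say $X=(X_m)\in\mc P$ is bounded below (resp.\ connective) if the underlying spectra of the $X_m$ are uniformly bounded below (resp.\ connective). The $\Phi_m$ assemble to a symmetric monoidal functor $\Phi:Sp^\G\to\mc P$. We let $\uTR$ be its right adjoint and put $\TR(X)=(\uTR X)^\G$.
\end{definition}

This is a form of the TR of polygonic spectra in \cite{KMN}. For a genuine spectrum $W$, we call the natural map $\varphi:\Phi^{C_p}W\to W^{tC_p}$ its Frobenius. For $X\in\mc P$, these give Borel $C_{p^m}$-equivariant maps $\varphi:X_m\to X_{m+1}^{tC_p}$.

\begin{lemma}\label{counit}
If $X\in\mc P$ is $c$-connective, then each $(\uTR X)^{\G_j}$ is $(c-1)$-connective, and the counit $\Phi\uTR X\to X$ is an equivalence. Moreover, $(\uTR X)^{\G_j}$ is the fiber of
\begin{equation}\label{NS}
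\varphi-\can:\prod_{i\ge0}X_{j+i}^{hC_{p^i}}\to\prod_{i\ge0}\big(X_{j+i+1}^{tC_p}\big)^{hC_{p^i}}.
\end{equation}
\end{lemma}
\begin{proof}
By adjunction, $(\uTR X)^{\G_j}=\lim_{m\ge j}X_m^{C_{p^{m-j}}}$. The terms of this limit are $c$-connective by isotropy separation, and the last claim follows from (\cite{NS}, Corollary II.4.7). Homotopy $C_p$-orbits commute with sequential limits of uniformly bounded below spectra. Hence \eqref{isotropy} gives $\Phi_j\uTR X\simeq\lim_{m>j}\Phi^{C_{p^{m-j}}}X_m=X_j$.
\end{proof}

\subsection{The category $\mc A$}
The $p$-th power maps $S^{\lambda_{j+1}}\to S^{\lambda_j}$ are compatible with Euler classes. Dualizing, we obtain a map in $Sp^\G$
\[e:=\colim_jS^{-\lambda_j}\to S^0.\]
It is a $\Phi$-equivalence, since $\Phi_mS^{\lambda_j}=S^0$ for $j>m$.

\begin{lemma}\label{vanishing}
If $Y\in Sp^\G$ is bounded below and $\Phi Y=0$, then $(e\otimes Y)/p=0$.
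\end{lemma}
\begin{proof}
The maps \eqref{transfer} are equivalences for each $S^{-\lambda_j}\otimes Y$. For $j\ge i$, the $j$-th transition map in
\[(e\otimes Y)^{\G_i}=\colim_j(S^{-\lambda_j}\otimes Y)^{\G_i}\]
is therefore obtained from $S^{-\lambda_j}\to S^{-\lambda_{j+1}}$ by tensoring with $Y^{\G_{j+1}}$ and taking homotopy orbits for $\G_i/\G_{j+1}$. After tensoring with $\F_p$, both spheres become $\Sigma^{-2}\F_p$, and a Borel equivariant map between these is determined by its degree. The degree is $p$, so the map is null. Thus $(e\otimes Y)^{\G_i}$ is bounded below and $\F_p$-acyclic, so it vanishes mod $p$.
\end{proof}

Let $O_m=\Sph_{T(h)}^{BC_{p^m}}$, and let $O$ be the colimit of the $O_m$ in $\CAlg(Sp_{T(h)})$. By (\cite{BCSY}, Theorem B), homotopy fixed points give a symmetric monoidal equivalence $\Fun(BC_{p^m},Sp_{T(h)})\simeq\Mod_{O_m}(Sp_{T(h)})$. We set
\[\mc B=\colim_m\Fun(BC_{p^m},Sp_{T(h)})\simeq\Mod_O(Sp_{T(h)}),\]
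and we write $|-|:\mc B\to Sp_{T(h)}$ for the forgetful functor, which is conservative and preserves colimits. Passing to $T(h)$-localized Borel spectra at each finite level defines a colimit-preserving symmetric monoidal functor $\beta:Sp^\G\to\mc B$.

\begin{lemma}\label{sections}
If every $\Phi_mY$ has $T(h)$-acyclic underlying spectrum, then the natural map $L_{T(h)}Y^\G\to|\beta Y|$ is an equivalence.
\end{lemma}
\begin{proof}
The target is the $T(h)$-local colimit of the $(L_{T(h)}Y^{\G_j})^{hC_{p^j}}$. Consider
\[(Y^{\G_j})_{hC_{p^j}}\to Y^\G\to(L_{T(h)}Y^{\G_j})^{hC_{p^j}}.\]
The first map is a $T(h)$-equivalence by \eqref{transfer}. The composite is the norm, which is a $T(h)$-equivalence by Kuhn's Tate vanishing theorem \cite{Kuhn}.
\end{proof}

Applying \ref{vanishing} to the cofiber of $e\to S^0$ shows that $\beta e$ is a left idempotent.

\begin{definition}
Let $\mc A=(\beta e)\mc B$, and let $\alpha=\beta(e\otimes-):Sp^\G\to\mc A$.
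\end{definition}

\begin{theorem}\label{kunneth}
The functor $\alpha$ inverts $\Phi$-equivalences between bounded below $\G$-spectra. The functor $\alpha\uTR:\mc P_{\ge0}\to\mc A$ is symmetric monoidal and preserves colimits, and $\alpha\uTR\Phi Y\simeq\alpha Y$ for $Y$ bounded below.
\end{theorem}
\begin{proof}
The first claim is \ref{vanishing} applied to the cofiber. The functor $\alpha$ is symmetric monoidal and preserves colimits, and $\uTR$ is lax symmetric monoidal. By \ref{counit}, the maps
\[Y\to\uTR\Phi Y,\qquad\uTR X\otimes\uTR X'\to\uTR(X\otimes X'),\qquad\colim\uTR X^i\to\uTR\colim X^i\]
are $\Phi$-equivalences between bounded below objects when $X,X'$, and the $X^i$ are connective. The case $Y=S^0$ gives the unit condition.
\end{proof}

\section{Norms and Change of Height}\label{sec3}
In this section, we compose $\alpha\uTR$ with the norm and show that the result depends only on height $n$ information.

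\subsection{Twisted THH}
Let $N_m=N_e^{C_{p^m}}$ be the norm of \cite{HHR}. The diagonal equivalences $N_m\simeq\Phi^{C_p}N_{m+1}$ give a symmetric monoidal functor $N:Sp_{\ge0}\to\mc P_{\ge0}$. It preserves sifted colimits, and hence all colimits of commutative rings. Since $\G$ is abelian, acting by $\gamma$ defines a symmetric monoidal automorphism $\tau$ of the identity functor of $\mc P$.

\begin{construction}\label{twisted}
For maps $s,t:A\to B$ of connective commutative rings, let $\mc H(s,t)$ be the coequalizer in $\CAlg(\mc P)$ of
\[Ns,\ \tau^{-1}Nt:NA\rightrightarrows NB.\]
For an automorphism $g$ of $A$, we write $\mc H(A,g)=\mc H(\id_A,g)$, with components $\mc H_m(A,g)$. We set
\[\mc N(A,g)=\alpha\uTR\mc H(A,g)\in\CAlg(\mc A).\]
\end{construction}

The underlying spectrum of $\mc H_m(A,g)$ is THH of $A$ with coefficients in the bimodule twisted by $g^{p^m}$, and $\TR(\mc H(A,g))$ is a case of TR with coefficients \cite{LM}\cite{KMN}. By edgewise subdivision, $\mc H(A,\id)$ consists of the restrictions of the cyclotomic spectrum $\THH(A)$ to the groups $C_{p^m}$ \cite{ABGHLM}. In particular, the cyclotomic trace gives a natural map of commutative rings
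\begin{equation}\label{trace}
K(A)\to\TR(\mc H(A,\id)).
\end{equation}
By \ref{kunneth}, the functor $(A,g)\mapsto\mc N(A,g)$ preserves colimits, and in particular tensor products.

Part (2) of the next lemma is the trace property of THH in the form we need.

\begin{lemma}\label{rotate}
\begin{enumerate}
\item The restriction of $\mc H_m(A,g)$ to the subgroup of order $p^i$ is $\mc H_i(A,g^{p^{m-i}})$.
\item Given $\pi:A\to B$, let $P$ be the pushout of $\pi$ and $\pi g$, with structure maps $i_1,i_2:B\to P$. Then
\[NB\otimes_{NA}\mc H(A,g)\simeq\mc H(i_2,i_1)\simeq NP\otimes_{N(B\otimes B)}NB,\]
where $B\otimes B\to P$ is $(i_2,i_1)$ and $NB\otimes NB\to NB$ is $(\id,\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), $\mc H_m(A,g)$ is the colimit, in commutative algebras, of the $\Z$-action $\tau^{-1}Ng$ on $N_mA$. Let $d=p^{m-i}$. The restriction of $N_mA$ is a coproduct of $d$ copies of $N_iA$, which $\Z$ permutes cyclically. The action is therefore induced from the action of $d\Z$ on one copy, which is the action defining $\mc H_i(A,g^d)$.

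For (2), a map from any of the three algebras to $X$ is a map $f:NB\to X$ together with a homotopy $f\circ N\pi\simeq f\tau^{-1}\circ N(\pi g)$.
\end{proof}

\begin{lemma}\label{basechange}
Let $X$ be an $N_{m+1}A$-module and $M$ a perfect $A$-module. The Frobenius of $N_{m+1}M\otimes_{N_{m+1}A}X$ is obtained from that of $X$ by applying $M^{\otimes p^m}\otimes_{A^{\otimes p^m}}-$.
\end{lemma}
\begin{proof}
The module $N_{m+1}M$ is dualizable, so tensoring with it commutes with Borel completion. Now apply the symmetric monoidal functor $\Phi^{C_p}$.
\end{proof}

A profinite set $\Omega$ with a continuous $\G$-action is a limit of finite $\G$-sets. We may thus view $\Sph^\Omega$ either as a ring with an automorphism $\gamma$ or as a genuine $\G$-spectrum.

\begin{lemma}\label{profinite}
There is a natural equivalence $\mc N(\Sph^\Omega,\gamma)\simeq\alpha(\Sph^\Omega)$. If a closed invariant subset $\Omega'\subset\Omega$ contains $\Omega^{\G_m}$ for all $m$, then $\alpha(\Sph^\Omega)\to\alpha(\Sph^{\Omega'})$ is an equivalence.
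\end{lemma}
\begin{proof}
For $\Omega$ finite, $N_m\Sph^\Omega$ is the dual of the $C_{p^m}$-set $\Map(C_{p^m},\Omega)$. Duality takes finite limits of finite $C_{p^m}$-sets to colimits of commutative algebras, as one checks on geometric fixed points. The equalizer corresponding to \ref{twisted} is $\Omega^{\G_m}$, so $\mc H(\Sph^\Omega,\gamma)\simeq\Phi(\Sph^\Omega)$. This extends to profinite $\Omega$ by filtered colimits, and both claims follow from \ref{kunneth}.
\end{proof}

\subsection{Purity}
We recall the purity theorem for algebraic $K$-theory.

\begin{theorem}\label{Kpurity}\cite{LMMT}\cite{CMNN}\cite{DGM}
Let $s\ge2$. The functor $L_{T(s)}K$ inverts $T(s-1)\oplus T(s)$-equivalences of $E_1$-rings. On connective $E_1$-rings, it agrees with $L_{T(s)}\TC$.
\end{theorem}

To apply it, we express $\alpha\uTR$ in terms of $\TC$. For $X\in\mc P$ bounded below, put $M_m=S^1_+\otimes_{C_{p^m}}X_m$. We have $M_0^{tC_p}=0$ and $M_{m+1}^{tC_p}\simeq S^1_+\otimes_{C_{p^m}}X_{m+1}^{tC_p}$, so $\varphi$ induces maps $M_m\to M_{m+1}^{tC_p}$. The Tate construction commutes with uniformly bounded below products. We obtain a natural map of cyclotomic spectra
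\[M(X):=\bigoplus_mM_m\to\prod_mM_m=:M'(X).\]
Since $M_m^{hS^1}\simeq\Sigma X_m^{hC_{p^m}}$, comparing \eqref{NS} with the formula of \cite{NS} for $\TC$ shows that $\TC(M'(X))$ is the $p$-completion of $\Sigma\TR(X)$.

\begin{lemma}\label{sum}
For $X\in\mc P$ bounded below, $\TC(M(X))$ is naturally the $p$-completion of $\Sigma(e\otimes\uTR X)^\G$.
\end{lemma}
\begin{proof}
Let $X^j=\Phi(S^{-\lambda_j})\otimes X$. Then $\colim_jX^j=X$, and $(e\otimes\uTR X)^\G=\colim_j\TR(X^j)$ because $S^{-\lambda_j}$ is dualizable. The functor $\TC/p$ commutes with filtered colimits of uniformly bounded below cyclotomic spectra (\cite{CMM}, Corollary 2.15). It therefore suffices to show that
\[M(X)=\colim_jM(X^j)\to\colim_jM'(X^j)\]
is an equivalence mod $p$. The underlying spectrum of $M_m$ is the cofiber of $\gamma-1$ on $X_m$. Hence that of $M'(X^j)/M(X^j)$ is the cofiber of a natural endomorphism of $\prod_mX^j_m/\bigoplus_mX^j_m$. For all but finitely many $m$, the map $X^j_m\to X^{j+1}_m$ is multiplication by $p$ on $\Sigma^{-2}X_m$. So the colimit of these quotients vanishes mod $p$.
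\end{proof}

\begin{theorem}\label{purity}
Let $(A,g)\to(A',g')$ be a map of connective $T(h)$-acyclic commutative rings with automorphisms. If $A\to A'$ is a $T(n)$-equivalence, then $\mc N(A,g)\to\mc N(A',g')$ is an equivalence.
\end{theorem}
\begin{proof}
By \ref{kunneth}, $\mc N(A,g)$ is a coequalizer of two endomorphisms of $\alpha\uTR NA$. It thus suffices to show that $W\mapsto|\alpha\uTR NW|$ inverts $T(n)$-equivalences of connective $T(h)$-acyclic spectra. By \ref{sections} and \ref{sum}, this functor is $\Sigma^{-1}L_{T(h)}\TC(M(NW))$.

Let $\Sph\langle W\rangle=\bigoplus_qW^{\otimes q}$ be the free $E_1$-algebra on $W$. The weight decomposition of the cyclic bar construction is
\[\THH(\Sph\langle W\rangle)\simeq\Sph\oplus\bigoplus_{q\ge1}S^1_+\otimes_{C_q}W^{\otimes q}\]
(\cite{KN}, Section 3), and the Frobenius maps weight $q$ to weight $pq$ by the diagonal. Indeed, in the model of \cite{ABGHLM}, the weight $q$ part is $(S^1\times\Delta^{q-1})_+\wedge_{C_q}W^{\wedge q}$, the cyclotomic structure is defined by the norm diagonals, and the inclusions of the barycenters respect it. The weights that are powers of $p$ therefore form a natural cyclotomic summand $M(NW)$. So our functor is a retract of $\Sigma^{-1}L_{T(h)}\TC(\Sph\langle W\rangle)$, which inverts $T(n)\oplus T(h)$-equivalences by \ref{Kpurity}.
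\end{proof}

\section{Nonvanishing for Lubin-Tate Theory}\label{sec4}
Let $k=\F_{p^{2n}}$, and let $E$ be the Lubin-Tate theory of the Honda formal group of height $n$ over $k$. Let $\mc O_D$ be the endomorphism ring of this formal group, and let $\mc O_F=W(\F_{p^n})\subset\mc O_D$, with fraction field $F$. The Morava stabilizer group $\GG=\mc O_D^\times\rtimes\Gal(k/\F_p)$, viewed as a discrete group, acts on the commutative ring $E$ by the Goerss-Hopkins-Miller theorem. We set
\[R=\tau_{\ge0}E,\qquad\pi_*R=W(k)[[u_1,\ldots,u_{n-1}]][u],\qquad\Rb=\pi_0R/p.\]
Both $\Rb=R/(p,u)$ and $k=\Rb/(u_1,\ldots,u_{n-1})$ are commutative $R$-algebras that are perfect as $R$-modules.

\begin{definition}\label{generic}
An element $g\in1+p\mc O_F$ is generic if $g^{p^m}$ generates $F$ over $\Q_p$ for every $m\ge0$.
\end{definition}

In this section, we fix a generic $g$ and prove that $\mc N(R,g)\ne0$. We abbreviate $\mc H=\mc H(R,g)$ and put $Y_m=\mc H_{m+1}^{tC_p}$, a commutative algebra in $\Fun(BC_{p^m},Sp)$. All bounds below must be uniform in $m$.

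\subsection{The Segal conjecture}
\begin{lemma}\label{algebra}
\begin{enumerate}
\item If $U$ is a finite spectrum of type $\ge h$, then $U\otimes R$ lies in the thick subcategory of $R$-modules generated by $\Rb$.
\item If $g'\in\mc O_F^\times$ generates $F$, then each $u_i$ is nilpotent in $\pi_0\mc H_0(R,g')/p$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), $\pi_*(U\otimes R)$ is a finitely generated $\pi_*R$-module. It is killed by a power of $p$, and by a power of $u$ since $U\otimes E=0$. So $U\otimes R$ is a finite extension of shifts of finitely generated $\Rb$-modules. These have finite free resolutions, as $\Rb$ is regular local.

For (2), $\pi_0\mc H_0(R,g')$ is the coequalizer of $\id$ and $g'$ on $\pi_0R$. Let $\mc O$ be its quotient by a prime ideal containing $p$. Then $g'$ lifts to an automorphism of the deformation over $\mc O$. Lifts of endomorphisms are unique, so $\Z_p[g']$ acts on the associated $p$-divisible group. Hence $F$ acts on the rational Tate module of its \'etale quotient over the fraction field of $\mc O$. This vector space has dimension less than $n$ over $\Q_p$, so it is zero. The formal group thus has height $n$ over the fraction field, and the prime ideal contains every $u_i$.
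\end{proof}

\begin{proposition}\label{segal}
For $U$ finite of type $\ge h$, there is a constant $c$ such that the fiber of $U\otimes\varphi:U\otimes\mc H_m\to U\otimes Y_m$ is $c$-truncated for all $m$.
\end{proposition}
\begin{proof}
By \ref{rotate}(1), the underlying map of $\varphi$ is the Frobenius of $\mc H_1(R,g')$, where $g'=g^{p^m}$. Its fiber $J$ is a module over $\mc H_0(R,g')$. By \ref{algebra}(1), it suffices to show that $\Rb\otimes_RJ$ is $n$-truncated. By \ref{algebra}(2), the $u_i$ act nilpotently on this module. If $u_i$ acts nilpotently on $\pi_*M$ and $M/u_i$ is $n$-truncated, then $M$ is $n$-truncated. So it suffices to show that $k\otimes_RJ$ is $n$-truncated.

For a $k\otimes k$-module $Q$, let $J(Q)$ be the fiber of the Frobenius of $N_1Q\otimes_{N_1(k\otimes k)}N_1k$. The source of this Frobenius is $Q\otimes_{k\otimes k}k$, which is exact in $Q$. The target is also exact in $Q$, because the cross terms of the $p$-th tensor power are induced (see \cite{NS}, Proposition III.1.1). By \ref{basechange} and \ref{rotate}(2), and since $g'$ acts trivially on $k$, we have
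\[k\otimes_RJ\simeq J(k\otimes_Rk).\]
The homotopy of $k\otimes_Rk$ is an exterior algebra over $k$ on $n$ classes of degree $1$ and one class of degree $3$. So $k\otimes_Rk$ is a finite extension of bimodules $\Sigma^ik$ with $i\le n+3$. Finally, $J(k)$ is the fiber of $\THH(k)\to\THH(k)^{tC_p}$, which is $(-3)$-truncated by B\"okstedt periodicity \cite{HM}.
\end{proof}

\subsection{Nilpotence of Euler classes}
We say that $a_m^N$ is null on a Borel $C_{p^m}$-spectrum $X$ if $X\to S^{N\lambda_m}\otimes X$ is null. These exponents add in cofiber sequences. We first treat the subgroup of order $p$.

\begin{proposition}\label{orderp}
For $U$ finite of type $\ge h$, there is an $N$ such that, for all $m\ge1$, $a_1^N$ is null on the restriction of $U\otimes Y_m$ to $C_p$.
\end{proposition}
\begin{proof}
By \ref{rotate}(1), the restriction of $Y_m$ is $\mc H_2(R,g')^{tC_p}$ with $g'=g^{p^{m-1}}$. This is an $R^{\otimes p}$-algebra. Apply \ref{basechange} and \ref{rotate}(2) to $\pi:R\to\Rb$ to obtain a $C_p$-equivariant equivalence
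\begin{equation}\label{reduction}
\Rb^{\otimes p}\otimes_{R^{\otimes p}}Y_m\simeq\Big(P^{\otimes p^2}\otimes_{(\Rb\otimes\Rb)^{\otimes p^2}}\Rb^{\otimes p^2}\Big)^{tC_p}.
\end{equation}
Here $P$ has homotopy in degrees $0$ through $4$. The Whitehead filtration of $P$ induces an equivariant multiplicative filtration on the ring in parentheses, with at most $4p^2+1$ graded pieces. These are modules over the piece of weight zero, which is the same construction with $\pi_0P$ in place of $P$. As $\Rb$ and $\pi_0P$ are discrete $\F_p$-algebras, that piece is an algebra over $\mc H_2(\F_p,\id)=\THH(\F_p)$, and hence over $\Z$ with the trivial action (\cite{NS}, Section IV.4).

The image of $a_1$ in $\pi_0(S^{\lambda_1}\otimes\Z^{tC_p})^{hC_p}=\widehat H^2(C_{p^2};\Z)$ is divisible by $p$. So $a_1^2$ is null on every $\Z^{tC_p}$-module, and $a_1^{8p^2+2}$ is null on \eqref{reduction} for all $m$.

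Now let $Y=\prod_mY_m$, with its $C_p$-action, and recall that $X^{tC_p}=\colim_N(S^{N\lambda_1}\otimes X)^{hC_p}$. Since $\Rb$ is perfect, the uniform bound and \ref{basechange} give
\[\Rb\otimes_RY^{tC_p}\simeq\Big(\prod_m\Rb^{\otimes p}\otimes_{R^{\otimes p}}Y_m\Big)^{tC_p}=0.\]
By \ref{algebra}(1), the ring $(\End(U)\otimes Y)^{tC_p}$ is zero. So some $a_1^N$ kills the unit of $\End(U)\otimes Y$, and this $N$ works for all $m$.
\end{proof}

To pass to the whole group, we use a vanishing line. Let $\lambda$ be the standard character of $S^1$ and $\lambda^p$ its $p$-th tensor power, with Euler classes $a$ and $b$ respectively.

\begin{lemma}\label{line}
For each $r\ge1$, there are a nonzero finite spectrum $V$ and an integer $M\ge1$ such that $b^M\otimes V$ factors through $a^{rM+1}\otimes V$ in $\Fun(BS^1,Sp)$.
\end{lemma}
\begin{proof}
Let $P_i$ be the spectrum of equivariant maps $S((rM+1)\lambda)_+\to S^{i\lambda^p}$. It is the dual of a Thom spectrum over $\mathbb{CP}^{rM}$, so it is finite and $(-2rM)$-connective. The obstruction to the factorization is the image in $\pi_0(\End(V)\otimes P_M)$ of the composite
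\[S^0\to P_0\xrightarrow{b}P_1\xrightarrow{b}\cdots\xrightarrow{b}P_M.\]
Each $b$ is zero on mod $p$ homology, because $c_1(\lambda^p)=p\,c_1(\lambda)$. So the obstruction has Adams filtration at least $M$.

For every $s$, there is a nonzero finite spectrum $V$ whose cohomology is free over the subalgebra $A(s)$ of the Steenrod algebra \cite{Mitchell}. For $s$ large, its Adams $E_2$-term vanishes above a line of slope $1/(4r)$ \cite{AD}\cite{MW}. Filtering $DV\otimes P_M$ by cells, we see that the $E_2$-term for $\End(V)\otimes P_M$ vanishes in stem $0$ above filtration $M/2+c$, with $c$ independent of $M$. The obstruction is zero once $M>2c$.
\end{proof}

\begin{definition}
A finite spectrum $V$ of type $\ge h$ is tame if there is an $N$ such that $a_m^N$ is null on $V\otimes Y_m$ for all $m\ge1$.
\end{definition}

The tame spectra form a thick subcategory.

\begin{proposition}\label{tame}
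There is a nonzero tame spectrum.
\end{proposition}
\begin{proof}
Let $U$ have type $h$, let $N$ be as in \ref{orderp}, and put $r=2N$. We regard $C_{p^m}$ as a subgroup of $S^1$, so that $a=a_m$. The circle $S(\lambda^p)$ has two cells, both of the form $C_{p^m}/C_p$. Hence $a^r$ is null on $S(\lambda^p)_+\otimes U\otimes Y_m$. It follows that, on $U\otimes Y_m$, the map $a^r$ factors through $b$, and so $a^{rM}$ factors through $b^M$ for every $M$.

Choose $V$ and $M$ as in \ref{line}. On $V\otimes U\otimes Y_m$ we then have $a^{rM}=\theta\circ a^{rM+1}$ for some $\theta$, that is, $(1-\theta a)\circ a^{rM}=0$. The endomorphism $\theta a$ is null on underlying spectra, so $1-\theta a$ is an equivalence of Borel spectra. Thus $a^{rM}$ is null on $V\otimes U\otimes Y_m$ for all $m$.
\end{proof}

The next argument is that of (\cite{HW}, Section 3).

\begin{proposition}\label{bounded}
If $V$ is tame, the spectra $V\otimes(\uTR\mc H)^{\G_j}$ are bounded above, uniformly in $j$.
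\end{proposition}
\begin{proof}
Let $c$ be as in \ref{segal}, and let $N\ge1$ witness that $V$ is tame. We tensor \eqref{NS} with $V$ and take $s>c+2N$. The map $\varphi$ is an isomorphism on $\pi_s$, so it suffices to show that $\can$ is zero on $\pi_s$.

Let $x\in\pi_s(V\otimes\mc H_m)^{hC_{p^i}}$, where $1\le i\le m$. Then $\varphi(a_m^Nx)=0$. The fiber of $(S^{N\lambda_m}\otimes V\otimes\varphi)^{hC_{p^i}}$ is $(c+2N)$-truncated, so $a_m^Nx=0$. Since $a_m$ induces an equivalence on $C_p$-Tate constructions, $\can(x)=0$.
\end{proof}

\subsection{The height of TR}
The lower bound on the height will come from comparing $g^{p^m}$ with the identity. For this we approximate $R$ by the commutative rings $Q_s=\Tot_s(k^{\otimes_R(\bullet+1)})$, with unit maps $q_s:R\to Q_s$.

\begin{lemma}\label{approx}
\begin{enumerate}
\item For each $s$, there is an $m$ with $q_sg^{p^m}\simeq q_s$ as maps of commutative rings.
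\item The map $\THH(R)\to\Tot\THH(k^{\otimes_R(\bullet+1)})$ is a $p$-completion.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), $Q_s$ is the cofiber of $I^{\otimes_R(s+1)}\to R$, where $I=\fib(R\to k)$. So it is connective, and $\pi_*Q_s$ is finite. We claim that $\pi_0\Map_{\CAlg}(R,Q_s)$ is finite. There are finitely many ring maps $\pi_0R\to\pi_0Q_s$. The lifts of a given map through the $i$-th Postnikov stage, if there are any, form a torsor under $\pi_0\Map_R(L_R,\Sigma^i\pi_iQ_s)$, where $L_R$ is the cotangent complex. This group is finite provided that each homotopy group of $k\otimes_RL_R$ is finite. That follows from the cofiber sequence $k\otimes_RL_R\to L_k\to L_{k/R}$, whose last two terms are almost perfect over $k$ (\cite{HA}, 7.2.4.31 and 7.4.3.18). This proves the claim. The group $g^{\Z_p}$ acts on this finite set, and all of its finite quotients are $p$-groups.

For (2), let $A=\THH(R)$ and $B=\THH(k)$, so that the cosimplicial ring is $B^{\otimes_A(\bullet+1)}$. Let $\mathfrak m$ be the maximal ideal of $\pi_0R$. By \ref{rotate}(2), $\Rb\otimes_RA$ is a finite extension of shifts of $\THH(\Rb)$. The latter has finitely generated homotopy groups over $\Rb$, because $\Rb$ is Noetherian and $F$-finite \cite{DM}. By the exact sequences
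\[\pi_{i-2}(A/p)\xrightarrow{u}\pi_i(A/p)\to\pi_i(\Rb\otimes_RA),\]
each $\pi_i(A/p)$ is finitely generated over $\pi_0R$. Hence $A/p$ is $\mathfrak m$-complete. The totalization is also $\mathfrak m$-complete, being a limit of $k$-modules. It therefore suffices to show that $M\to\Tot(B^{\otimes_A(\bullet+1)}\otimes_AM)$ is an equivalence for $M=A/(p,u_1,\ldots,u_{n-1})$. This holds for $B$-modules. It holds for the Postnikov truncations of $M$, which are finite extensions of shifts of discrete $k$-modules. Since $B$ is connective, it holds for their limit $M$.
\end{proof}

If $v$ is a self-map of a finite spectrum $U$, we say that $v^K$ vanishes in a ring $A$ if its image in $\pi_*(\End(U)\otimes A)$ is zero. For a $v_s$-self-map of a type $s$ spectrum, this holds for some $K$ if and only if $A$ is $T(s)$-acyclic.

\begin{proposition}\label{height}
The ring $\TR(\mc H)$ is $T(s)$-acyclic for $s>h$, but it is not $T(h)$-acyclic.
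\end{proposition}
\begin{proof}
There is a map $(\tau_{\ge0}\Sph_{K(n)},\id)\to(R,g)$. By \eqref{trace}, $\TR(\mc H)$ is an algebra over $K(\tau_{\ge0}\Sph_{K(n)})$, which is $T(s)$-acyclic for $s>h$ by \ref{Kpurity}.

Suppose that $v^K$ vanishes in $\TR(\mc H)$, where $v$ is a $v_h$-self-map of a type $h$ spectrum. Given $s$, choose $m$ as in \ref{approx}(1). Using \ref{rotate}(1), we have ring maps
\[\TR(\mc H)\to\mc H_s(R,g^{p^m})^{hC_{p^s}}\to\THH(Q_s)^{hC_{p^s}}\to\big(\Tot_s\THH(k^{\otimes_R(\bullet+1)})\big)^{hC_{p^s}}.\]
So $v^K$ vanishes in each of the rings on the right. They form a tower whose limit is the $p$-completion of $\THH(R)^{hS^1}$, by \ref{approx}(2). The $\lim^1$ term in the Milnor sequence is an ideal of square zero, so $v^{2K}$ vanishes in the limit. Hence $\THH(R)^{hS^1}$ and its algebra $\THH(R)^{tS^1}$ are $T(h)$-acyclic, and therefore so is $\TC(R)$. By \ref{Kpurity}, $L_{T(h)}K(E)=0$. This contradicts Yuan's redshift theorem for Lubin-Tate theories \cite{Yuan}.
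\end{proof}

\begin{theorem}\label{nonzero}
If $g$ is generic, then $\mc N(R,g)\ne0$.
\end{theorem}
\begin{proof}
By \ref{tame} and the thick subcategory theorem \cite{HS}, the tame spectra are the finite spectra of type $\ge s$ for some finite $s\ge h$. If $s=h$, then $\TR(\mc H)$ is $T(h)$-acyclic by \ref{bounded}, contrary to \ref{height}. So $s>h$. Let $U$ have type $s-1$, with a $v_{s-1}$-self-map $v$. We claim:
\begin{itemize}
\item[($*$)] There is no $K$ such that $v^Ka_m$ is null on $U\otimes Y_m$ for all $m\ge1$.
\end{itemize}
Indeed, $U/v^K$ is tame, so for some $N$ the map $a_m^N$ on $U\otimes Y_m$ lifts through $v^K$ for all $m$. If $v^Ka_m$ were null, then $a_m^{N+1}$ would be null, and $U$ would be tame.

If $s-1>h$, then some $v^K$ vanishes in $\TR(\mc H)$ by \ref{height}, and hence in every $Y_m^{hC_{p^m}}$. This contradicts ($*$). So $U$ has type $h$.

Suppose now that $\mc N(R,g)=\beta e\otimes\beta\uTR\mc H$ is zero. The composite $S^{-\lambda_j}\to\one\to\beta\uTR\mc H$ factors through this object, so it is null for every $j$. By \ref{sections}, this means that the class
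\[a_j\in\pi_0\big(\End(U)\otimes(S^{\lambda_j}\otimes\uTR\mc H)^\G\big)\]
is killed by a power of $v$. The cell structure of $S^{\lambda_j}$ exhibits $(S^{\lambda_j}\otimes\uTR\mc H)^\G$ as an extension of $\TR(\mc H)$, $\Sigma(\uTR\mc H)^{\G_j}$, and $\Sigma^2(\uTR\mc H)^{\G_j}$. Since $DU\otimes U/v$ is tame, \ref{bounded} shows that $v$ acts injectively on the homotopy of $\End(U)\otimes(S^{\lambda_j}\otimes\uTR\mc H)^\G$ above a degree that does not depend on $j$. So there is a single $K$ with $v^Ka_j=0$ for all $j$. Applying the maps
\[(S^{\lambda_j}\otimes\uTR\mc H)^\G\to(S^{\lambda_j}\otimes\mc H_j)^{hC_{p^j}}\xrightarrow{\varphi}(S^{\lambda_j}\otimes Y_j)^{hC_{p^j}},\]
we contradict ($*$).
\end{proof}

\section{Idempotents from Quasi-Galois Extensions}\label{sec5}
We now construct idempotents in $\mc A$, pull them back to $Sp_{T(h)}$, and deduce the theorems of the introduction.

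\subsection{Fixed points of the centralizer}
Let $Z\subset\GG$ be the centralizer of $F$. An element of $Z$ acts trivially on the residue field $\F_{p^n}$ of $\mc O_D$, so its Galois component lies in $\Gal(k/\F_{p^n})$. Since $F$ is a maximal subfield, we get
\[Z=\mc O_F^\times\times\Gal(k/\F_{p^n})\cong\Delta\times\Z_p^n\]
with $\Delta$ finite. If $g$ is generic, then $Z$ is the centralizer of every $g^{p^m}$. As a discrete group, it acts on $(R,g)$ and hence on $\mc N(R,g)$. The following proposition completes the proof of Theorem \ref{1.4}.

\begin{proposition}\label{galois}
Let $g$ and $g'$ be generic.
\begin{enumerate}
\item If $g^{p^m}$ and $g'^{p^m}$ are not conjugate in $\GG$ for any $m$, then $\mc N(R,g)\otimes\mc N(R,g')=0$.
\item There is an equivalence $\mc N(R,g)\otimes\mc N(R,g)\simeq\Sph^Z\otimes\mc N(R,g)$ of algebras over the first factor. It takes the $Z$-action on the second factor to the translation action on $\Sph^Z$.
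\end{enumerate}
\end{proposition}
\begin{proof}
The homotopy of $L_{K(n)}(E\otimes E)$ is the ring of continuous functions $\GG\to\pi_*E$, with $x\otimes y$ corresponding to $\sigma\mapsto x\,\sigma(y)$ \cite{DH}. The space of commutative ring maps out of $\Sph^\GG$ is discrete, and such a map is determined by its effect on idempotents. We therefore have maps
\[R\otimes R\to\tau_{\ge0}L_{K(n)}(E\otimes E)\leftarrow\Sph^\GG\otimes R\]
of algebras over the first copy of $R$. They are $\GG\times\GG$-equivariant, where $(g,g')$ acts on the right hand side by $\sigma\mapsto g\sigma g'^{-1}$ on $\GG$ and by $g$ on $R$. Both maps are $T(n)$-equivalences of connective $T(h)$-acyclic rings. By \ref{purity} and \ref{profinite},
\[\mc N(R,g)\otimes\mc N(R,g')\simeq\mc N(R\otimes R,g\otimes g')\simeq\alpha(\Sph^\GG)\otimes\mc N(R,g).\]
The $\G_m$-fixed points of $\GG$ are the elements that conjugate $g'^{p^m}$ to $g^{p^m}$. In case (1), there are none. In case (2), they form the subset $Z$, on which $\G$ acts trivially. Both claims now follow from the second part of \ref{profinite}.
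\end{proof}

Let $\Lambda=\Delta\times\Z^n\subset Z$. The category $\mc A$ is linear over $Sp_{T(h)}$, so norm maps for finite groups are equivalences in it \cite{Kuhn}. Hence $(-)^{h\Lambda}\simeq\Sigma^{-n}(-)_{h\Lambda}$ commutes with tensor products and colimits in $\mc A$.

\begin{corollary}\label{kappa}
For $g$ generic, $\kappa_g:=\mc N(R,g)^{h\Lambda}$ is a right idempotent in $\mc A$. In the situation of \ref{galois}(1), $\kappa_g\otimes\kappa_{g'}=0$.
\end{corollary}
\begin{proof}
On the locally constant functions $\Z_p\to\F_p$, the operator $f(x)\mapsto f(x+1)-f(x)$ is surjective, and its kernel consists of the constants. It follows that $\Sph\to(\Sph^Z)^{h\Lambda}$ is an equivalence mod $p$. By \ref{galois}(2), the unit of $\kappa_g$ induces an equivalence $\mc N(R,g)\to\mc N(R,g)\otimes\kappa_g$. Taking $\Lambda$-fixed points in the first factor shows that $\kappa_g\to\kappa_g\otimes\kappa_g$ is an equivalence. The second claim follows by taking fixed points in \ref{galois}(1).
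\end{proof}

We now let $g$ vary. Let $q=p$ if $p$ is odd and $q=4$ if $p=2$. The elements of $\mc O_F$ of trace $1$ form a coset of a lattice of rank $n-1$, which meets each proper subfield in a subset of smaller dimension. So it contains a generator of $F$. Let $\mc T\cong\Z_p^{n-1}$ be a ball around such a generator in this coset, small enough to be disjoint from its nontrivial Galois conjugates. For $t\in\mc T$, put
\[g_t=\exp(qt).\]
Then $g_t$ is generic, and $\Nm_{F/\Q_p}(g_t)=\exp(q)$. For $s\ne t$, the elements $g_s^{p^m}$ and $g_t^{p^m}$ have different minimal polynomials, so they are not conjugate in $\GG$.

\begin{proposition}\label{family}
There is a right idempotent $\kappa\in\mc A$, with the structure of an $\Sph^{\mc T}$-algebra, whose stalk $\kappa\otimes_{\Sph^{\mc T}}\Sph$ at each $t\in\mc T$ is $\kappa_{g_t}$.
\end{proposition}
\begin{proof}
The ring $L_{K(n)}(\Sph^{\mc T}\otimes E)$ is the Lubin-Tate theory of the Honda formal group over the perfect ring of locally constant functions $\mc T\to k$. Lubin-Tate theory is functorial in such pairs (\cite{Ell2}, Theorem 5.0.2). So the continuous family $(g_t)$ defines an automorphism $g_{\mc T}$ of its connective cover $R_{\mc T}$. It is $\Sph^{\mc T}$-linear, commutes with $Z$, and is compatible with the evaluation maps to $(R,g_t)$. Put
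\[\kappa=\mc N(R_{\mc T},g_{\mc T})^{h\Lambda}.\]
Evaluation at $t$ gives a $T(n)$-equivalence $R_{\mc T}\otimes_{\Sph^{\mc T}}\Sph\to R$. Since $\mc N$ preserves pushouts, \ref{profinite} and \ref{purity} identify the stalk of $\kappa$ at $t$ with $\kappa_{g_t}$.

For a profinite set $\Omega$, an $\Sph^\Omega$-module $X\in\mc A$ is zero if its stalks are. Indeed, for $U$ of type $h$, $\pi_*(U\otimes|X|)$ is then a module over the ring of locally constant functions on $\Omega$ whose stalks all vanish. The multiplication $\kappa\otimes\kappa\to\kappa$ is linear over $\Sph^{\mc T\times\mc T}$. Its stalk at $(t,t)$ is the multiplication of $\kappa_{g_t}$, and its stalk at $(s,t)$ for $s\ne t$ is $\kappa_{g_s}\otimes\kappa_{g_t}\to0$. These are equivalences by \ref{kappa}.
\end{proof}

\subsection{The cyclotomic tower}
Carmeli, Schlank, and Yanovski \cite{CSY} construct a tower of $(\Z/p^r)^\times$-Galois extensions $\Sph_{T(s)}[\omega_{p^r}]$ of $\Sph_{T(s)}$ at each height $s\ge1$. They split over Lubin-Tate theory of height $s$. We need two further facts.

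\begin{theorem}\label{cyclotomic}
\begin{enumerate}
\item \textnormal{(\cite{CSY}, Section 5.2; \cite{HL})} The space $\Omega_r$ of commutative ring maps $\Sph_{T(n)}[\omega_{p^r}]\to E$ is a $(\Z/p^r)^\times$-torsor. An element $g\in\mc O_F^\times$ acts on it by $\Nm(g)^{\pm1}$, with a sign that depends only on conventions.
\item \textnormal{(\cite{BMCSY}, Theorem B and the discussion following it)} There is a $(\Z/p^r)^\times$-equivariant equivalence of $T(h)$-local commutative rings
\[L_{T(h)}K(\Sph_{T(n)}[\omega_{p^r}])\simeq L_{T(h)}K(\Sph_{T(n)})\otimes\Sph_{T(h)}[\omega_{p^r}].\]
\end{enumerate}
\end{theorem}

Part (1) comes from the description of the $E$-homology of $K(\Z/p^r,n)$ by the top exterior power of the Honda group. Frobenius acts on the relevant torsor by a sign, which is why we chose $k$ of even degree.

Let $\mu\subset\Z_p^\times$ be the torsion subgroup, so that $\exp(q)$ generates $\Z_p^\times/\mu$. We identify $\G$ with $\Z_p^\times/\mu$ by $\gamma\mapsto\exp(q)^{\pm1}$. Suppose $\Nm(g)=\exp(q)$ and $p^r=qp^m$, and let $\gamma$ act on $\Omega_r$ through $g$. By \ref{cyclotomic}(1), we may choose the sign, independently of $g$, so that $\Omega_r/\mu$ is the $\G$-set $\G/\G_m$ with the Galois group $C_{p^m}$ acting by translation.

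The rings $S_m=\Sph_{T(h)}[\omega_{qp^m}]^{h\mu}$ form a tower of $C_{p^m}$-Galois extensions. Their units induce maps $O_m\to S_m^{hC_{p^m}}=\Sph_{T(h)}$, and hence a map $\chi:O\to\Sph_{T(h)}$. Let $\chi^*:\mc B\to Sp_{T(h)}$ be extension of scalars along $\chi$, and put $e_{\cyc}=\chi^*\beta e$. This is a left idempotent, and $\chi^*$ restricts to a colimit-preserving symmetric monoidal functor
\[\chi^*:\mc A\to e_{\cyc}Sp_{T(h)}.\]

\begin{proposition}\label{pullback}
The spectrum $e_{\cyc}$ is $K(h)$-acyclic, and $\chi^*\kappa_{g_t}\ne0$ for every $t\in\mc T$.
\end{proposition}
\begin{proof}
Over Lubin-Tate theory of height $h$, each $S_m$ splits. So each transition map $\chi^*S^{-\lambda_j}\to\chi^*S^{-\lambda_{j+1}}$ becomes multiplication by $p$ on a free module of rank one, which proves the first claim.

Let $g=g_t$. As $\mc N(R,g)$ is a $\kappa_g$-algebra, it suffices to show that $\chi^*\mc N(R,g)\ne0$. Let $p^r=qp^m$ and $B=\tau_{\ge0}\Sph_{T(n)}[\omega_{p^r}]$. Combining \ref{cyclotomic}(2), \ref{Kpurity}, and \eqref{trace}, we obtain Galois equivariant ring maps
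\[\Sph_{T(h)}[\omega_{p^r}]\to L_{T(h)}K(B)\to|\beta\uTR\mc H(B,\id)|.\]
Evaluation gives a Galois equivariant map $(B,\id)\to(\Sph^{\Omega_r}\otimes R,g\otimes g)$. Apply $\mc N$, use \ref{profinite}, and take $\mu$-fixed points. The result is a $C_{p^m}$-equivariant map of commutative algebras in $\mc A$
\[S_m\otimes\one_{\mc A}\to\alpha(\Sph^{\G/\G_m})\otimes\mc N(R,g).\]

Let $Q$ be the commutative $O$-algebra of maps $\one_{\mc A}\to\mc N(R,g)$. The homotopy $C_{p^m}$-fixed points of the target above are $\mc N(R,g)$, and the map $O_m\to Q$ induced by the unit of the target is the structure map of $Q$. Since that unit factors equivariantly through $S_m$, the structure map factors as
\[O_m\xrightarrow{\chi}\Sph_{T(h)}\to Q.\]
Hence $Q\to Q\otimes_{O_m}\Sph_{T(h)}$ has a $Q$-linear retraction, and $X\to X\otimes_{O_m}\Sph_{T(h)}$ is split injective for the $Q$-module $X=|\mc N(R,g)|$. Let $U$ have type $h$. Passing to the colimit over $m$, we find that
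\[\pi_*(U\otimes X)\to\pi_*(U\otimes\chi^*\mc N(R,g))\]
is injective. The source is nonzero by \ref{nonzero}.
\end{proof}

\subsection{Proofs of Main Theorems}
We now assume $h\ge3$, so that $\mc T\cong\Z_p^{h-2}$ is a Cantor set.

\begin{proof}[Proof of Theorem \ref{1.2}]
For a closed subset $C\subset\mc T$, the ring $\Sph^C$ is a right idempotent in $\Sph^{\mc T}$-modules, and $C\mapsto\Sph^C$ takes intersections to meets and binary unions to joins. Put
\[k_C=\chi^*(\kappa\otimes_{\Sph^{\mc T}}\Sph^C).\]
By \ref{family}, this is an idempotent algebra over the idempotent algebra $\chi^*\kappa$, so it is a right idempotent in $e_{\cyc}Sp_{T(h)}$. The assignment $C\mapsto k_C$ preserves binary joins and nonempty meets. In particular, it preserves the order, and $k_C\otimes k_{\{t\}}=k_{C\cap\{t\}}$. We have $k_\emptyset=0$, while $k_{\{t\}}=\chi^*\kappa_{g_t}\ne0$ by \ref{pullback}. Thus $k_{\{t\}}\le k_C$ if and only if $t\in C$, and so $k_C\le k_{C'}$ implies $C\subset C'$.

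By \ref{interval} and \ref{mono}, the right idempotents of $e_{\cyc}Sp_{T(h)}$ form an interval in the lattice of smashing localizations of spectra, with top element $L_h^f$. Since $e_{\cyc}$ is $K(h)$-acyclic, this interval lies above $L_h$. We let $L_C$ be the localization corresponding to $k_C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1.1}]
The localizations $L_{\{t\}}$ give the lower bound. By Krause's theorem \cite{Krause}, a smashing localization of a compactly generated triangulated category is determined by the maps between compact objects that it kills. There are only countably many maps between finite $p$-local spectra up to isomorphism, and this gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1.3}]
The upper bound follows as above. Write $m(H)=m_{\mc J}(H)$ and $h=\max_Hm(H)$. Let $f_{\mc J}$ be the right idempotent of the finite localization away from $\mc J$. Since $\Phi^H$ is symmetric monoidal and preserves colimits and finite objects, $\Phi^Hf_{\mc J}$ belongs to the finite localization away from $\Phi^H\mc J$. So $\Phi^Hf_{\mc J}=L^f_{m(H)}\Sph$, where $L_{-1}^f=0$.

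Inflation $i_*$ preserves smashing classes (\cite{Carrick}, Proposition 3.12), so $f_C=f_{\mc J}\otimes i_*L_C\Sph$ is a right idempotent in $Sp^G$. Since $L_{h-1}^f\le L_C\le L_h^f$, we have
\[\Phi^Hf_C=\begin{cases}L^f_{m(H)}\Sph&m(H)<h,\\L_C\Sph&m(H)=h.\end{cases}\]
Hence the $f_C$ are pairwise distinct, and so are their Bousfield classes. The localizations $L_C$ and $L_h^f$ kill the same finite spectra, and the $\Phi^H$ are jointly conservative. So the finite acyclics of $f_C$ are those of $f_{\mc J}$, namely $\mc J$.
\end{proof}

\begin{example}
Let $E(m_0,\ldots,m_r)$ be one of the smashing $C_{p^r}$-spectra of (\cite{Carrick}, Theorem 4.10). If some $m_i\ge3$, it shares its finite acyclics with $2^{\aleph_0}$ other smashing Bousfield classes.
\end{example}

\begin{remark}
For $h=2$, everything before this subsection remains valid, but $\mc T$ is a single point. In that case, \ref{pullback} gives a nonzero $K(2)$-acyclic $T(2)$-local spectrum, as in \cite{BHLS}, and our method does not decide whether $[L_2,L_2^f]$ is finite. At higher heights, we have counted the smashing localizations but not classified them. In particular, we do not know whether there is one strictly between $L_\emptyset$ and $L_{\{t\}}$.
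\end{remark}

\begin{thebibliography}{99}
\bibitem{AD} D. W. Anderson and D. M. Davis. A vanishing theorem in homological algebra. \emph{Comment. Math. Helv.} 48, 1973.
\bibitem{ABGHLM} V. Angeltveit, A. Blumberg, T. Gerhardt, M. Hill, T. Lawson, and M. Mandell. Topological cyclic homology via the norm. \emph{Doc. Math.} 23, 2018.
\bibitem{BBB} S. Balchin, D. Barnes, and T. Barthel. Profinite equivariant spectra and their tensor-triangular geometry. Preprint, 2024.
\bibitem{BF} P. Balmer and G. Favi. Generalized tensor idempotents and the telescope conjecture. \emph{Proc. Lond. Math. Soc.} 102, 2011.
\bibitem{BS} P. Balmer and B. Sanders. The spectrum of the equivariant stable homotopy category of a finite group. \emph{Invent. Math.} 208, 2017.
\bibitem{BCSY} T. Barthel, S. Carmeli, T. Schlank, and L. Yanovski. The chromatic Fourier transform. arXiv:2210.12822.
\bibitem{BHNNNS} T. Barthel, M. Hausmann, N. Naumann, T. Nikolaus, J. Noel, and N. Stapleton. The Balmer spectrum of the equivariant homotopy category of a finite abelian group. \emph{Invent. Math.} 216, 2019.
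\bibitem{BC} M. Behrens and J. Carlisle. Periodic phenomena in equivariant stable homotopy theory. arXiv:2406.19352.
\bibitem{BMCSY} S. Ben-Moshe, S. Carmeli, T. Schlank, and L. Yanovski. Descent and cyclotomic redshift for chromatically localized algebraic $K$-theory. arXiv:2309.07123.
\bibitem{Bousfield} A. K. Bousfield. On the telescopic homotopy theory of spaces. \emph{Trans. Amer. Math. Soc.} 353, 2001.
\bibitem{BHLS} R. Burklund, J. Hahn, I. Levy, and T. Schlank. $K$-theoretic counterexamples to Ravenel's telescope conjecture. arXiv:2310.17459.
\bibitem{BHLM} R. Burklund, M. Hausmann, I. Levy, and L. Meier. Periodicity in $G$-spectra. arXiv:2612.04707.
\bibitem{CSY} S. Carmeli, T. Schlank, and L. Yanovski. Chromatic cyclotomic extensions. arXiv:2103.02471.
\bibitem{Carrick} C. Carrick. Smashing localizations in equivariant stable homotopy. arXiv:1909.08771.
\bibitem{CMM} D. Clausen, A. Mathew, and M. Morrow. $K$-theory and topological cyclic homology of henselian pairs. \emph{J. Amer. Math. Soc.} 34, 2021.
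\bibitem{CMNN} D. Clausen, A. Mathew, N. Naumann, and J. Noel. Descent and vanishing in chromatic algebraic $K$-theory via group actions on ring spectra. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57, 2024.
\bibitem{DH} E. Devinatz and M. Hopkins. Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups. \emph{Topology} 43, 2004.
\bibitem{DGM} B. Dundas, T. Goodwillie, and R. McCarthy. \emph{The local structure of algebraic $K$-theory}. Springer, 2013.
\bibitem{DM} B. Dundas and M. Morrow. Finite generation and continuity of topological Hochschild and cyclic homology. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50, 2017.
\bibitem{HW} J. Hahn and D. Wilson. Redshift and multiplication for truncated Brown-Peterson spectra. \emph{Ann. of Math.} 196, 2022.
\bibitem{HM} L. Hesselholt and I. Madsen. On the $K$-theory of finite algebras over Witt vectors of perfect fields. \emph{Topology} 36, 1997.
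\bibitem{HHR} M. Hill, M. Hopkins, and D. Ravenel. On the nonexistence of elements of Kervaire invariant one. \emph{Ann. of Math.} 184, 2016.
\bibitem{HL} M. Hopkins and J. Lurie. Ambidexterity in $K(n)$-local stable homotopy theory. Preprint, 2013.
\bibitem{HS} M. Hopkins and J. Smith. Nilpotence and stable homotopy theory II. \emph{Ann. of Math.} 148, 1998.
\bibitem{Keller} B. Keller. A remark on the generalized smashing conjecture. \emph{Manuscripta Math.} 84, 1994.
\bibitem{KMN} A. Krause, J. McCandless, and T. Nikolaus. Polygonic spectra and TR with coefficients. Preprint, 2023.
\bibitem{KN} A. Krause and T. Nikolaus. Lectures on topological Hochschild homology and cyclotomic spectra. Lecture notes.
\bibitem{Krause} H. Krause. Smashing subcategories and the telescope conjecture: an algebraic approach. \emph{Invent. Math.} 139, 2000.
\bibitem{Kuhn} N. Kuhn. Tate cohomology and periodic localization of polynomial functors. \emph{Invent. Math.} 157, 2004.
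\bibitem{LMMT} M. Land, A. Mathew, L. Meier, and G. Tamme. Purity in chromatically localized algebraic $K$-theory. \emph{J. Amer. Math. Soc.} 37, 2024.
\bibitem{LL} D. J. Lee and I. Levy. Topological Hochschild homology of the image of $j$. Preprint, 2023.
\bibitem{LM} A. Lindenstrauss and R. McCarthy. On the Taylor tower of relative $K$-theory. \emph{Geom. Topol.} 16, 2012.
\bibitem{Lurie} J. Lurie. Chromatic homotopy theory. Lecture notes, 2010.
\bibitem{HA} J. Lurie. \emph{Higher algebra}. 2017.
\bibitem{Ell2} J. Lurie. Elliptic cohomology II: Orientations. Preprint, 2018.
\bibitem{MW} H. Miller and C. Wilkerson. Vanishing lines for modules over the Steenrod algebra. \emph{J. Pure Appl. Algebra} 22, 1981.
\bibitem{Mitchell} S. Mitchell. Finite complexes with $A(n)$-free cohomology. \emph{Topology} 24, 1985.
\bibitem{NS} T. Nikolaus and P. Scholze. On topological cyclic homology. \emph{Acta Math.} 221, 2018.
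\bibitem{OAI} OpenAI. Cyclic length and chromatic fixed-point loss. Preprint, github.com/openai/math, 2026.
\bibitem{Rav84} D. Ravenel. Localization with respect to certain periodic homology theories. \emph{Amer. J. Math.} 106, 1984.
\bibitem{Rav92} D. Ravenel. \emph{Nilpotence and periodicity in stable homotopy theory}. Princeton University Press, 1992.
\bibitem{Yuan} A. Yuan. Examples of chromatic redshift in algebraic $K$-theory. arXiv:2111.10837.
\end{thebibliography}

\end{document}
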